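\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{conj}{Conjecture}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}

\newcommand{\T}{\mathrm{T}}
\newcommand{\cP}{\mathcal{P}}

\title{Asymptotic existence of amicable Hadamard pairs \\ and optimal arrangements of $2d$ lines in $\mathbb{C}^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
In this paper we prove that for every odd $v\geq 3$ there is an amicable pair of Hadamard matrices of order $2^tv$ whenever $t\geq 2^{\kappa^{\log^* v}}$, where $\kappa$ is an absolute constant. This bound grows more slowly than any fixed iterate of the logarithm. The previous bound, due to Verma, is of order $\log v$. The proof combines a product and a sum construction for complete complementary codes with the solution of Waring's problem in friable numbers. Each of the new pairs gives a multiplication construction for equiangular tight frames of size $d\times 2d$.
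\end{abstract}

\maketitle

\section{Introduction}

How small can the largest absolute inner product among $N$ unit vectors in $\mathbb{C}^d$ be? This is the packing problem in complex projective space \cite{CHS96}. By the bound of Welch \cite{W74}, the answer is at least $\sqrt{(N-d)/(d(N-1))}$, and a configuration with exactly this value is called a $d\times N$ \textit{equiangular tight frame} (ETF). Fallon and Iverson expect the bound to be sharp for $N=2d$.

\begin{conj}\cite{FI25}\label{conj:etf}
A complex $d\times 2d$ ETF exists in each dimension $d$.
\end{conj}

A computer-assisted proof is available for $d\leq 165$ \cite{IJM24}. Most of the known infinite families come from real Hadamard and conference matrices with additional structure. The richest input is an \textit{amicable pair}, which consists of a symmetric Hadamard matrix $X$ and a skew Hadamard matrix $Y$ with $XY^{\T}=YX^{\T}$. Glazyrin \cite{G26} recently showed that such a pair of order $N$ turns any $d\times 2d$ ETF into a $dN\times 2dN$ ETF. This leads to an older existence problem, which contains the Hadamard conjecture together with its symmetric and skew versions.

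\begin{conj}\cite{SY92}\label{conj:amic}
Every multiple of $4$ is the order of an amicable pair.
\end{conj}

The usual way to measure progress on such conjectures is to fix an odd number $v$ and ask for which $t$ the order $2^tv$ can be realized. Conjecture \ref{conj:amic} says that $t=2$ always suffices. For ordinary Hadamard matrices, Seberry \cite{S76} proved that $t$ can be taken to be about $2\log v$. The constant was lowered in \cite{C95,CHK97}, and we refer to \cite{dL09,A26} for results with $t=o(\log v)$. For skew and amicable matrices, even the existence of some $t$ was a long-standing problem. It has just been solved by Verma \cite{V26}, who obtained amicable pairs for all $t\geq 8w$, where $w$ is the number of ones in the binary expansion of $(v-1)/2$. For a typical $v$ this bound is about $4\log v$.

All logarithms in the paper are binary. We write $\log^{(j)}$ for the $j$-th iterate of the logarithm, and $\log^* x$ for the number of times the logarithm must be applied to $x$ to get a number that is at most $1$. Our main result is the following.

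\begin{theorem}\label{thm:main}
There is an absolute constant $\kappa$ such that, for every odd $v\geq 3$ and every integer
\[
t\geq 2^{\kappa^{\log^* v}},
\]
there exists an amicable pair of Hadamard matrices of order $2^tv$.
\end{theorem}

In particular, for any fixed $j$ and all sufficiently large odd $v$, every $t\geq\log^{(j)}v$ works. It follows that at least $x/\log^{(j)}x$ integers up to $x$ are orders of amicable pairs once $x$ is large. The bound in Theorem \ref{thm:main} still tends to infinity, and we do not settle either of the two conjectures.

The paper has the following structure. Section \ref{sect:background} collects definitions and the two results that we use without proof. One of them, due to Verma, reduces Theorem \ref{thm:main} to a problem on complementary sequences. In Section \ref{sect:operations} we describe how to multiply and add the lengths of complete complementary codes. In Section \ref{sect:digit} we use these operations to reach every length with very few sequences, which is the main work. Section \ref{sect:etf} gives the consequences for ETFs.

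\section{Hadamard matrices and complementary sequences}\label{sect:background}

A \textit{Hadamard matrix} of order $N$ is an $N\times N$ matrix $H$ with entries $\pm1$ and $HH^{\T}=NI$. It is \textit{skew} if $H+H^{\T}=2I$. Kronecker powers of $H_2=\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$ are Hadamard matrices of all orders $2^s$.

We identify a finite real sequence with its generating polynomial. For a matrix $A(z)$ of real Laurent polynomials, we put $A^*(z)=A(z^{-1})^{\T}$. A \textit{T-family of length $a$} is a list of polynomials $f_1,\ldots,f_r$ of degree less than $a$, with coefficients in $\{0,1,-1\}$, such that each of $1,z,\ldots,z^{a-1}$ occurs in exactly one of them and
\[
f_1f_1^*+\cdots+f_rf_r^*=a.
\]
We call $r$ the \textit{size} of the family. The families of size $4$ are the classical T-sequences \cite{SY92}. The constant $1$ is a T-family of length $1$. Given T-families of lengths $a$ and $a'$, we can multiply the members of the second one by $z^a$ and take the union. This \textit{concatenation} is a T-family of length $a+a'$ whose size is the sum of the two sizes.

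\begin{prop}\cite[Lemma 3.4(a) and Theorem 3.5]{V26}\label{prop:verma}
If there is a T-family of length $a$ and size $r$, then there is an amicable pair of order $2^t(2a+1)$ for every $t\geq 4r$.
\end{prop}

Verma's bound follows from Proposition \ref{prop:verma} by concatenating Golay sequences along the binary expansion of $a$. We will construct much smaller T-families. Our intermediate objects are the binary complete complementary codes of \cite{TL72,SH88}, written in matrix form. An \textit{$(M,L)$-code} is an $M\times M$ matrix $A(z)$ such that each entry is a polynomial of degree $L-1$ with all $L$ coefficients equal to $\pm1$, and
\[
AA^*=ML\,I_M.
\]
Since $A$ is square, $A^*A=ML\,I_M$ as well. An $(M,1)$-code is the same thing as a Hadamard matrix.

\begin{lem}\label{lem:row}
An $(M,L)$-code gives a T-family of length $ML$ and size $M$.
\end{lem}

\begin{proof}
Let $g_0,\ldots,g_{M-1}$ be the entries of its first row, so that $\sum_b g_bg_b^*=ML$. Take $f_b=z^{bL}g_b$.
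\end{proof}

The second result we need is arithmetic. A positive integer is \textit{$y$-friable} (or $y$-smooth) if none of its prime factors exceeds $y$. Building on the work of Harper \cite{H16}, Drappeau and Shao \cite{DS16} solved Waring's problem in friable numbers. In particular, they proved that every large integer $n$ is a sum of boundedly many squares of $(\log n)^{O(1)}$-friable numbers. We use only the following consequence.

\begin{prop}\cite{DS16}\label{prop:friable}
There are absolute constants $k,\gamma,n_0\geq 1$, with $k$ an integer, such that every integer $n>n_0$ is a sum of at most $k$ positive integers that are $(\log n)^\gamma$-friable.
\end{prop}

The letters $k$, $\gamma$, $n_0$ keep this meaning for the rest of the paper.

\section{Product and sum constructions}\label{sect:operations}

\subsection{Products}

The first lemma is well known. Part (ii) is the doubling of Golay \cite{G61}, and part (iii) is the paraunitary product of codes; see, for example, \cite{DBMLG18}.

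\begin{lem}\label{lem:product}
Let $A$ be an $(M,L)$-code.
\begin{enumerate}[\rm(i)]
\item There is a $(2M,L)$-code.
\item If $M$ is even, there is an $(M,2L)$-code.
\item If $B$ is an $(M,L')$-code, there is an $(M,MLL')$-code.
\end{enumerate}
\end{lem}

\begin{proof}
The three codes are
\[
A\otimes H_2,\qquad
A\cdot\left(I_{M/2}\otimes\begin{pmatrix}1&1\\z^L&-z^L\end{pmatrix}\right),\qquad
A(z)\,\mathrm{diag}\bigl(1,z^L,\ldots,z^{(M-1)L}\bigr)\,B(z^{ML}).
\]
The first case is clear. An entry of the second matrix has the form $f\pm z^Lg$, where $f$ and $g$ are entries of $A$. An entry of the third one is $\sum_{b=0}^{M-1}A_{ab}(z)z^{bL}B_{bc}(z^{ML})$, and each exponent less than $MLL'$ arises in this sum exactly once. So all coefficients are $\pm1$. Finally, every factor $F$ in these products is such that $FF^*$ is a scalar matrix, and multiplying the scalars gives $2ML$ and $ML\cdot ML'$, as required.
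\end{proof}

\subsection{Sums}

The next construction starts from the familiar $2\times 2$ array that is used to compose complementary sequences \cite{G61,T74}. Kronecker products make its blocks commute. We then delay the columns according to a Latin square, which restores the $\pm1$ condition.

\begin{lem}\label{lem:sum}
If there are an $(M,L_1)$-code and an $(M,L_2)$-code, where $M$ is a power of $2$, then there is a $(2M^2,M(L_1+L_2))$-code.
\end{lem}

\begin{proof}
Denote the two codes by $A$ and $B$, and put $L=L_1+L_2$. The reversed matrices $\tilde A=z^{L_1-1}A^*$ and $\tilde B=z^{L_2-1}B^*$ are codes with the same parameters. With $I=I_M$, define
\[
R=\begin{pmatrix}
A\otimes I& z^{L_1}\,I\otimes B\\
-I\otimes\tilde B& z^{L_2}\,\tilde A\otimes I
\end{pmatrix}.
\]
Both diagonal blocks of $RR^*$ equal $(ML_1+ML_2)I_{M^2}$. The upper right block is
\[
-A\otimes\tilde B^*+z^{L_1-L_2}\tilde A^*\otimes B=-z^{1-L_2}A\otimes B+z^{1-L_2}A\otimes B=0.
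\]
Hence $RR^*=ML\,I_{2M^2}$.

We label the columns of $R$ by triples $(\varepsilon,b,c)$, where $\varepsilon\in\{1,2\}$ is the block and $b,c\in\mathbb{Z}_M$ are the indices in the two tensor factors. All entries of $R$ have degree less than $L$. Fix a row and an exponent $j$ with $0\leq j<L$. The power $z^j$ occurs in exactly $M$ entries of this row, always with coefficient $\pm1$. These entries lie in a single block, and in their labels one of $b,c$ is fixed while the other runs through $\mathbb{Z}_M$. Thus $b+c$ takes each value exactly once.

Let $\Delta$ be the diagonal matrix whose entry at $(\varepsilon,b,c)$ is $z^{\rho L}$, where $\rho\in\{0,\ldots,M-1\}$ represents $b+c$. By the previous paragraph, each of $1,z,\ldots,z^{ML-1}$ occurs in exactly one entry of each row of $R\Delta$, with coefficient $\pm1$, and no other powers occur. Let $H$ be a Hadamard matrix of order $2M^2$. Then every entry of $R\Delta H$ has $ML$ coefficients, all equal to $\pm1$, and
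\[
(R\Delta H)(R\Delta H)^*=2M^2\cdot ML\,I_{2M^2}. \qedhere
\]
\end{proof}

\subsection{Keeping track of the powers of two}

Both operations introduce an unwanted power of $2$ into the length. For an integer $s\geq1$ and a real number $e\geq 0$, let
\[
\cP(s,e)=\{n\geq 1:\ \text{there is a }(2^s,\,2^{\lfloor e\rfloor}n)\text{-code}\}.
\]
By Lemma \ref{lem:product}(i) and (ii), this set can only grow when $s$ or $e$ increases, and it is closed under multiplication by $2$. It contains $1$ because $H_2$ is a $(2,1)$-code. We use these facts without further mention.

\begin{lem}\label{lem:rules}
Let $r\geq1$ and $j\geq 0$ be integers.
\begin{enumerate}[\rm(i)]
\item If $n\in\cP(s,e+j)$, then $2^jn\in\cP(s,e)$.
\item A product of at most $r$ elements of $\cP(s,e)$ belongs to $\cP(s,r(e+s))$.
\item A nonempty sum of at most $r$ elements of $\cP(s,e)$ belongs to $\cP(4rs,e+4rs)$.
\end{enumerate}
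\end{lem}

\begin{proof}
Part (i) follows from the definition, and part (ii) from repeated use of Lemma \ref{lem:product}(iii). By Lemma \ref{lem:sum}, a sum of two elements of $\cP(s,e)$ lies in $\cP(2s+1,e+s)$. For (iii) we add the summands in pairs, then add the results in pairs, and so on. After $i$ rounds the first parameter is $s_i=2^i(s+1)-1$, and the second one is $e+s_0+\cdots+s_{i-1}\leq e+2^i(s+1)$. We need $h=\lceil\log r\rceil$ rounds, and $2^h(s+1)\leq 4rs$.
\end{proof}

The point of these rules is that a product does not increase $s$, however many factors it has. A sum of boundedly many terms multiplies $s$ by a constant.

\section{Digit construction}\label{sect:digit}

We say that $(s,e)$ \textit{covers $m$ digits}, where $m$ is a real number, if $\cP(s,e)$ contains all positive integers up to $2^m$. We will show that a pair covering $m$ digits gives a pair covering exponentially many digits, while $s$ grows only by a constant factor.

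\subsection{A starting bound}

To begin the induction we need $s+e$ to be a small fraction of $m$. The following greedy argument is of the same kind as the one used with Golay lengths in \cite{A26}.

\begin{lem}\label{lem:start}
For every sufficiently large $m$, there is a pair $(s,e)$ with $s+e\leq m/8$ that covers $m$ digits.
\end{lem}

\begin{proof}
Applying Lemma \ref{lem:sum} to a $(2,1)$-code and a $(2,2)$-code, we get an $(8,6)$-code. So $3\in\cP(3,1)$, and $3^b\in\cP(3,4b)$ by Lemma \ref{lem:rules}(ii). By Lemma \ref{lem:rules}(i), all numbers $2^a48^b$ with $a,b\geq0$ belong to $\cP(3,0)$.

Since $\log 48$ is irrational, its positive multiples are dense modulo $1$. Therefore, for every sufficiently large $n$, there is a number $g=2^a48^b$ with $0\leq n-g\leq 2^{-400}n$. We subtract such numbers until the remainder is bounded, and write the remainder as a sum of ones. This represents any $n\leq 2^m$ as a sum of at most $r=\lceil m/400\rceil+c$ elements of $\cP(3,0)$, where $c$ is an absolute integer constant. By Lemma \ref{lem:rules}(iii), the pair $(12r,12r)$ covers $m$ digits, and $24r\leq m/8$ for large $m$.
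\end{proof}

\subsection{The induction step}

The proof of the next lemma has two parts. Friable numbers give a code for any $n$ in the larger range, but with an exponent $e$ of about $\frac14\log n$, which is far too large. Such codes are nevertheless good enough for integers whose last binary digits are zeros. In the second part we build the last digits of $n$ in blocks of doubling lengths. The blocks are combined by multiplication rather than addition, so their number has no effect on $s$.

\begin{lem}\label{lem:step}
Let $m\geq\log n_0$, and suppose that $(s,e)$ covers $m$ digits and $s+e\leq m/8$. Then the pair
\[
(s',e')=(256ks,\ 13km^2)
\]
covers $\ell=2^{m/\gamma}$ digits, and $s'+e'\leq 17km^2$.
\end{lem}

\begin{proof}
Note that $m\geq 8$, and put $s_1=4ks\leq km/2$. First we show that
\begin{equation}\label{eq:rough}
n\in\cP\left(s_1,\ \tfrac14\log n+km\right)\qquad\text{for all }1\leq n\leq 2^\ell.
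\end{equation}
This is clear for $n\leq 2^m$. Otherwise $n>n_0$ and $(\log n)^\gamma\leq\ell^\gamma=2^m$. By Proposition \ref{prop:friable}, $n$ is a sum of at most $k$ positive integers that are $2^m$-friable.

Take the prime factorization of one of these summands, and keep merging two factors as long as some two have product at most $2^m$. At the end, all factors are at most $2^m$, and all but at most one of them exceed $2^{m/2}$. Their number is therefore at most $1+(2\log n)/m$. Each factor lies in $\cP(s,e)$ and $s+e\leq m/8$, so by Lemma \ref{lem:rules}(ii) the summand lies in
\[
\cP\left(s,\ \tfrac14\log n+\tfrac m8\right).
\]
Now Lemma \ref{lem:rules}(iii) gives \eqref{eq:rough}, because $m/8+s_1\leq km$.

From \eqref{eq:rough} and Lemma \ref{lem:rules}(i) we obtain, for any integer $j\geq 0$,
\begin{equation}\label{eq:shifted}
2^jb\in\cP(s_1,km)\qquad\text{whenever }1\leq b\leq\min\{2^{4j},2^\ell\}.
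\end{equation}

We turn to the second part. It suffices to show that $n\in\cP(s',e')$ for odd $n$ with $2^m<n\leq 2^\ell$. Let $\lambda=2^h$ be the largest power of $2$ for which $2^{2\lambda}\leq n$. Then $n<2^{4\lambda}$ and $h\leq\log\ell\leq m$.

We construct odd integers $q_0,\ldots,q_h$ with $q_i\equiv n\pmod{2^{2^i}}$, starting from $q_0=1$. Given $q_i$, we have $nq_i^{-1}\equiv1\pmod{2^{2^i}}$. Hence the least positive residue of $nq_i^{-1}$ modulo $2^{2^{i+1}}$ has the form
\[
u_i=1+2^{2^i}b_i,\qquad 0\leq b_i<2^{2^i},
\]
and we set $q_{i+1}=q_iu_i$. The last number $q=q_h=u_0\cdots u_{h-1}$ satisfies
\[
q\equiv n\pmod{2^\lambda},\qquad q\leq 2^{2+4+\cdots+2^h}<2^{2\lambda}\leq n.
\]
Thus $n=q+2^\lambda b$ with $1\leq b<n<2^{4\lambda}$, and \eqref{eq:shifted} shows that $2^\lambda b\in\cP(s_1,km)$.

By \eqref{eq:shifted} again, each $u_i$ is a sum of at most two elements of $\cP(s_1,km)$, so it lies in $\cP(8s_1,km+8s_1)$. There are at most $m$ of these factors, and $km+16s_1\leq 9km$. Therefore, Lemma \ref{lem:rules}(ii) gives $q\in\cP(8s_1,9km^2)$. One more addition yields
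\[
n=q+2^\lambda b\in\cP(64s_1,\ 9km^2+64s_1).
\]
Since $64s_1=s'$ and $64s_1\leq 32km\leq 4km^2$, both claims follow.
\end{proof}

\subsection{Iteration}

Define the increasing functions
\[
\psi(m)=\gamma\log m,\qquad \varphi(m)=17k\,\psi(m)^2\qquad(m\geq 2).
\]
We fix an absolute constant $m_0\geq\max\{8,\log n_0\}$ so large that, for all $m\geq m_0$, Lemma \ref{lem:start} applies and
\begin{equation}\label{eq:large}
\psi(m)\leq\varphi(m)\leq m/8,\qquad \varphi(\varphi(m))\leq\log m.
\end{equation}
Put $m_1=2^{m_0/\gamma}$. Since $\psi(m_1)=m_0>\psi(m_0)$, we have $m_1>m_0$.

\begin{prop}\label{prop:cover}
There is an absolute constant $K\geq 2$ such that, for every $m\geq m_1$, some pair $(s,e)$ with
\[
s\leq K^{\log^*m},\qquad s+e\leq\varphi(m)
\]
covers $m$ digits.
\end{prop}

\begin{proof}
Let $\mu_0=m$ and $\mu_{i+1}=\psi(\mu_i)$, and let $j$ be the first index with $\mu_j<m_1$. Then $j\geq1$ and $\mu_j\geq m_0$. By \eqref{eq:large}, two steps of this sequence take a number $\mu$ to at most $\log\mu$, so $j\leq 2\log^*m+1$.

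Lemma \ref{lem:start} provides a pair that covers $\mu_j$ digits and has $s+e\leq\mu_j/8\leq m_1$. Suppose that we have a pair with $s+e\leq\mu_{i+1}/8$ covering $\mu_{i+1}$ digits. Lemma \ref{lem:step} gives a pair that covers $2^{\mu_{i+1}/\gamma}=\mu_i$ digits. The sum of its parameters is at most $17k\mu_{i+1}^2=\varphi(\mu_i)\leq\mu_i/8$, so the argument can be repeated. After $j$ steps we cover $m$ digits with $s+e\leq\varphi(m)$ and
\[
s\leq m_1(256k)^{2\log^*m+1}.
\]
This is the required bound, because $\log^*m\geq1$.
\end{proof}

It remains to remove the last unwanted power of $2$. For T-families we can do this by concatenation.

\begin{theorem}\label{thm:family}
For every $a\geq1$ there is a T-family of length $a$ and size at most
\[
(2\log^*a+1)\,2^{K^{\log^*a}}+2^{m_1}.
\]
\end{theorem}

\begin{proof}
Suppose that $m=\log a\geq m_1$, and take $(s,e)$ from Proposition \ref{prop:cover}. Put $E=s+\lfloor e\rfloor\leq\varphi(m)$ and write
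\[
a=2^En+a',\qquad 0\leq a'<2^E.
\]
Then $1\leq n\leq 2^m$, so there is a $(2^s,2^{\lfloor e\rfloor}n)$-code. By Lemma \ref{lem:row}, it gives a T-family of length $2^En$ and size $2^s\leq 2^{K^{\log^*a}}$.

We repeat this procedure with $a'$ in place of $a$ until the remainder is less than $2^{m_1}$. Since $a'<2^{\varphi(\log a)}$, it follows from \eqref{eq:large} that two rounds take $a$ to a number not exceeding $\log a$. Hence there are at most $2\log^*a+1$ rounds. We cover the final remainder by fewer than $2^{m_1}$ families of length $1$ and concatenate all the families obtained.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $r$ be the size of the T-family of length $a=(v-1)/2$ given by Theorem \ref{thm:family}. We have $\log^*a\leq\log^*v$ and $\log^*v\geq 1$, so $4r\leq 2^{\kappa^{\log^*v}}$ for a sufficiently large absolute constant $\kappa$. Now Proposition \ref{prop:verma} applies.
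\end{proof}

\section{Amicable pairs and equiangular tight frames}\label{sect:etf}

We first restate Theorem \ref{thm:main} in terms of all orders up to a given bound.

\begin{cor}\label{cor:count}
Fix $j\geq1$. For every sufficiently large $x$, there is a power of two $Q$ with $4\leq Q\leq\log^{(j)}x$ such that every positive multiple of $Q$ up to $x$ is the order of an amicable pair. At least $x/\log^{(j)}x$ integers up to $x$ are orders of amicable pairs, and hence of symmetric and of skew Hadamard matrices.
\end{cor}

\begin{proof}
Let $u=\log^*x$ and $Q=2^t$, where $t=\lceil 2^{\kappa^u}\rceil$. The number $\log^{(j)}x$ exceeds a tower of twos of height $u-j-1$, so it is greater than $2Q$ when $u$ is large. A multiple of $Q$ up to $x$ has the form $2^{t'}v$ with $t'\geq t$ and $v\leq x$ odd. For $v\geq3$ we apply Theorem \ref{thm:main}. For $v=1$ amicable pairs are classical \cite{SY92}. The number of these multiples is at least $x/(2Q)$.
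\end{proof}

The new orders can be used in each of the known constructions that start from an amicable pair or a skew Hadamard matrix.

\begin{cor}\label{cor:etf}
Let $N=2^tv$, with $v$ and $t$ as in Theorem \ref{thm:main}.
\begin{enumerate}[\rm(i)]
\item If a $d\times 2d$ ETF exists, then a $dN\times 2dN$ ETF exists.
\item There is an ETF of size $(N/2-1)\times(N-1)$.
\item Conjecture \ref{conj:etf} holds for $d=N/2$, $d=N-1$, $d=3(N-1)$, and $d=((N-1)^r+1)/2$ for all $r\geq 2$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (i) follows from Theorem \ref{thm:main} and \cite[Theorem 2]{G26}. Part (ii) is the construction of Renes and Strohmer \cite{R07,S08} applied to the skew matrix $I+C$ of the pair. For (iii), the matrix $I+iC/\sqrt{N-1}$ is the Gram matrix of an ETF with $d=N/2$. The case $d=N-1$ is obtained by doubling the frame from (ii) as in \cite{FI25}. The last two cases follow from \cite[Theorems 3 and 5]{G26}.
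\end{proof}

In particular, for any fixed $j$ and large $x$, the family $d=N-1$ gives ETFs in at least $x/\log^{(j)}x$ odd dimensions up to $x$. For comparison, the Paley constructions and their doubles give $O(x/\log x)$ dimensions.

\section{Discussion}\label{sect:discuss}

The dependence on $\log^*v$ in Theorem \ref{thm:main} comes from the number of applications of Lemma \ref{lem:step}. Each of them uses a bounded number of sums, and a sum increases the order of a code from $M$ to $2M^2$. Then Proposition \ref{prop:verma} turns the order of the code into the exponent $t$. A sum construction that multiplied the order only by a constant, at a comparable cost in length, would remove one exponential from the bound.

A bound independent of $v$ seems to require a different idea. By Proposition \ref{prop:verma}, it would follow from T-families of bounded size in every length. Verma \cite[Remark 3.9]{V26} observes that the base sequence conjecture would give amicable pairs for all $t\geq16$ in this way.

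Finally, we have not tried to estimate $\kappa$, and Theorem \ref{thm:main} is not intended to improve the tables of small orders. Lemmas \ref{lem:product} and \ref{lem:sum} are explicit, and it would be interesting to see how they perform when the decompositions of the length are chosen by a computer.

\end{document}
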